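\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\OO}{\mathcal O}
\newcommand{\KK}{\mathcal K}
\newcommand{\PP}{\mathcal P}
\newcommand{\CC}{\mathcal C}
\newcommand{\BB}{\mathcal B}
\newcommand{\MM}{\mathcal M}
\newcommand{\TT}{\mathcal T}
\newcommand{\II}{\mathcal I}
\newcommand{\JJ}{\mathcal J}
\newcommand{\EE}{\mathfrak E}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Prim}{\operatorname{Prim}}
\newcommand{\Kpt}{K^{\mathrm{pt}}}
\newcommand{\Kcirc}{K^{\mathrm{circ}}}
\newcommand{\Kfin}{K^{\mathrm{fin}}}
\newcommand{\st}[1]{\par\medskip\noindent{\bf #1}\ }
\newcommand{\pf}{\par\smallskip\noindent{\em Proof:}\ }
\newcommand{\QED}{\hfill\rule{1.5mm}{3mm}\par\medskip}
\numberwithin{equation}{section}

\title{Classification of Nonsimple Direct Limits of Cuntz-Circle Algebras\\
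and of $\OO_\infty$-Stable $C^*$-Algebras by $K$-Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify all direct limits of Cuntz-circle algebras, with no condition on simplicity, parity, or the connecting maps. The invariant consists of the ideal lattice of $A$, the total $K$-theory of the ideals of $C(S^1)\otimes A$, and explicit convolution operators between these groups. We then classify all separable nuclear $\OO_\infty$-stable $C^*$-algebras, stable or unital, whose ideals satisfy the UCT. Here the primitive ideal space is arbitrary, and the invariant consists of the $K_0$-groups of the ideals of $H\otimes A$, for certain algebras $H$ with finitely many ideals. In both theorems, isomorphisms of the invariant correspond exactly to approximate unitary equivalence classes of isomorphisms of stable or unital algebras. Filtered $K$-theory with coefficients is not complete, even for limits of even Cuntz-circle algebras. In the general case, no continuous homotopy invariant which involves a bounded number of ideals at a time is complete.
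\end{abstract}

\section{Introduction}

This paper gives a $K$-theoretic classification of arbitrary direct limits of Cuntz-circle algebras. These are the finite direct sums of algebras $C(X)\otimes M_r\otimes\OO_m$, with $X$ a point, an interval or the circle, and $2\le m\le\infty$. Lin and Phillips \cite{LP} classified the simple limits in which every $m$ is even and the maps to the limit are approximately absorbing. We drop all three assumptions.

Our invariant $\Kcirc(A)$ is defined in 2.1. It records the ideal lattice of $A$ and the $K$-groups, with integer and finite coefficients, of the ideals of $A$ and of $C(S^1)\otimes A$. These groups are connected by convolution operators, whose kernels are $K$-theory classes on open subsets of the torus.

\st{Theorem A.} (Corollaries 5.2 and 5.4) {\em Let $A$ and $B$ be unital direct limits of Cuntz-circle algebras. Every isomorphism $\Kcirc(A)\to\Kcirc(B)$ which takes $[1_A]$ to $[1_B]$ is induced by an isomorphism $A\to B$, unique up to approximate unitary equivalence. Limits which are not necessarily unital are classified by $\Kcirc$ together with a scale.}

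\medskip
With a larger supply of coefficients, no direct limit structure is needed. Let $\KK$ denote the compact operators, and let $\PP$ be the stable UCT Kirchberg algebra with $K_0(\PP)=0$ and $K_1(\PP)=\Z$. A {\em test algebra} is a $C^*$-algebra with finitely many ideals, each of whose simple subquotients is isomorphic to $\KK$ or $\PP$. The invariant $\Kfin(A)$ records the ideal lattice of $A$ and the $K_0$-groups of the ideals of $H\otimes A$, for all test algebras $H$. Its operations are the maps induced by homomorphisms between test algebras.

\st{Theorem B.} (Theorem 5.5) {\em Let $A$ and $B$ be separable nuclear $\OO_\infty$-stable $C^*$-algebras, both stable or both unital, all of whose ideals satisfy the UCT. Every isomorphism $\Kfin(A)\to\Kfin(B)$, preserving the class of the unit in the unital case, is induced by an isomorphism $A\to B$, unique up to approximate unitary equivalence.}

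\medskip
Nothing is assumed about the primitive ideal space, the real rank, or the existence of projections. Removing the UCT hypothesis is equivalent to solving the UCT problem affirmatively (Remark 5.6).

One would like to use only the total $K$-theory of the ideals of $A$ itself. For our direct limits, this is possible when there are enough projections.

\st{Theorem C.} (Corollary 5.2) {\em If every ideal of $A$ is generated by projections, for instance if $A$ has real rank zero, then in Theorem A one may replace $\Kcirc$ by the ideal lattice and the total $K$-theory of the ideals.}

\medskip
In general it is impossible, even if all subquotients are added to the invariant.

\st{Theorem D.} (Theorem 5.7 and Corollary 5.8) {\em There are two unital direct limits of even Cuntz-circle algebras which have the same ideal lattice and the same filtered $K$-theory with coefficients, but are not stably isomorphic. For every $n$, there are two algebras as in Theorem B which are not stably isomorphic, although they agree on all continuous homotopy invariants involving at most $n$ chains of ideals at a time.}

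\medskip
In particular, one cannot bound the number of ideals of the test algebras in Theorem B. We do not determine the range of either invariant.

For simple algebras, the theorem of \cite{LP} was superseded by the Kirchberg--Phillips theorem \cite{Ph}, \cite{R2}. For nonsimple algebras, Kirchberg \cite{Ki} showed that stable separable nuclear $\OO_\infty$-stable algebras are isomorphic once they are equivalent in ideal-related $KK$-theory; a full proof is due to Gabe \cite{G2}. We use that theorem as an input. The problem it leaves, and the one treated here, is to produce such an equivalence from $K$-groups attached to the two algebras separately.

This has been done for particular primitive ideal spaces. The cases include one nontrivial ideal (R{\o}rdam \cite{R1}), finite spaces of accordion type (Meyer and Nest \cite{MN2}, Bentmann and K\"ohler \cite{BK}), some other small spaces \cite{ARR}, zero-dimensional Hausdorff spaces (Dadarlat and Pasnicu \cite{DP}, Dadarlat and Meyer \cite{DM}), and the interval when the $K$-theory is rational (Bentmann and Dadarlat \cite{BD}). Meyer and Nest showed that filtered $K$-theory is incomplete over certain finite spaces \cite{MN2}. In the last section of \cite{MN1} they raise the problems of finding a general tractable invariant and of treating infinite spaces. Recently Bunke \cite{Bu} described ideal-related $E$-theory by cosheaves with values in a stable $\infty$-category, for locally compact Hausdorff spaces and for unions of finite open subspaces. We know of no earlier complete $K$-theoretic invariant covering all primitive ideal spaces, or all limits of Cuntz-circle algebras. Theorem C is the closest of our results to earlier work; compare \cite{DP} and the invariant of \cite{ALL}.

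Several of the ideas used below come from elsewhere. The passage from finite objects to their limit in Theorem B is the argument of Brown--Adams representability \cite{Ad}, \cite{Ne}. It was brought into $KK$-theory in \cite{DSS} and extended to dualizable categories in \cite{Ef}. The model for both of our invariants is the multicoefficient theorem of Dadarlat and Loring \cite{DL}. Enriching an invariant by tensoring with $C(S^1)$ was done for the Cuntz semigroup in \cite{ADPS}. Our uniqueness argument uses the one point compactification of $\N$ as in \cite{Da}. The algebras in Theorem D are assembled in the manner of \cite{DE}. The winding number which separates them is related to the determinant invariant of \cite{NT}; see \cite{GJL} and \cite{Ca} for stably finite examples in a similar spirit.

The paper is organized as follows. Section 1 reduces existence and uniqueness of isomorphisms to statements about the terms of an approximating sequence in $E$-theory. Section 2 uses Poincar\'e duality to express morphisms out of a building block by convolutions. It costs nothing to allow any closed spin$^c$ manifold in place of the circle, so we also classify stabilized tensor products of AH algebras with $\OO_\infty$. Section 3 proves a duality between test algebras and finite cell objects. Section 4 constructs the two homomorphisms behind Theorem D. The theorems themselves are proved in Section 5.

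\st{0.1 Definition} Let $\CC$ be the class of separable nuclear $\OO_\infty$-stable $C^*$-algebras all of whose ideals satisfy the UCT of \cite{RS}. Two algebras are {\em of the same kind} if both are stable or both are unital. An invariant $\mathrm{Inv}$ {\em strongly classifies} a stable or unital algebra $A\in\CC$ if the following holds for every $B\in\CC$ of the same kind. Each isomorphism $\mathrm{Inv}(A)\to\mathrm{Inv}(B)$, preserving the class of the unit in the unital case, is induced by an isomorphism $A\to B$, and this isomorphism is unique up to approximate unitary equivalence.

\st{0.2 Conventions} (1) Apart from multiplier algebras, all $C^*$-algebras are separable. Ideals are closed and two-sided, sums of ideals are closed sums, and direct systems are sequences. Unitary equivalences use multiplier unitaries. Approximately unitarily equivalent isomorphisms induce the same map on each of our invariants.

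(2) Tensor products are maximal. For nuclear $H$, every ideal of $H\otimes A$ is a sum of ideals $J\otimes I$, and $\Prim(H\otimes A)=\Prim H\times\Prim A$ (see \cite[IV.3.4]{Bl2}). An isomorphism $\Phi$ from the ideal lattice of $A$ to that of $B$ therefore induces one from the ideal lattice of $H\otimes A$ to that of $H\otimes B$. We call it $\Phi$ too. It satisfies $\Phi(J\otimes I)=J\otimes\Phi(I)$.

(3) Groups written with a subscript $*$ are $\Z/2$-graded. We use \cite{Bl1} for standard facts on $KK$-theory and $E$-theory.

\section{Labelled algebras and approximating sequences}

Ideals which are disjoint in a building block may generate ideals which meet in the limit. We therefore work with families of ideals on which no lattice relations are imposed. In this section we set up $E$-theory for such families, and state the form of Kirchberg's theorem that we need.

\st{1.1 Definition} A {\em labelled algebra} is a $C^*$-algebra $D$ with a sequence of ideals $(D_\lambda)_{\lambda\in\N}$. The letter $F$ always denotes a finite subset of $\N$. We put $D_F=\bigcap_{\lambda\in F}D_\lambda$, with $D_\emptyset=D$. A homomorphism $D\to D'$ is {\em equivariant} if it maps each $D_\lambda$ into $D'_\lambda$. The labelling is {\em exhaustive} if every ideal of $D$ is the sum of the $D_\lambda$ it contains. Exhaustive labellings exist, because $\Prim D$ is second countable.

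\medskip
Let $\Omega$ be the set of all subsets of $\N$, topologized by the countable basis $\Omega_F=\{z:F\subset z\}$. A labelling is the same thing as a continuous map $\Prim D\to\Omega$, namely $\mathfrak p\mapsto\{\lambda:D_\lambda\not\subset\mathfrak p\}$. (Compare \cite[Section 2.9]{MN1}.) So labelled algebras are $C^*$-algebras over $\Omega$, with $D(\Omega_F)=D_F$. We write $\EE$ for the $E$-theory category over $\Omega$ of Dadarlat and Meyer, and $E(D,D')=E_0(D,D')$ for its groups of morphisms. These are defined by asymptotic morphisms which asymptotically map each $D(U)$ into $D'(U)$.

\st{1.2 Facts} We use the following results from Section 2 and Theorem 3.10 of \cite{DM}.

(1) The functor from labelled algebras to $\EE$ is the universal half-exact, stable, homotopy invariant functor. As in ordinary $E$-theory, every morphism is a composite of classes of equivariant homomorphisms and inverses of such classes. Hence a transformation between functors on $\EE$ is natural as soon as it is natural for homomorphisms.

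(2) The category $\EE$ is triangulated, and suspension has period two. The exact triangles are those isomorphic to triangles of extensions. Countable $c_0$-direct sums are coproducts.

(3) A morphism $D\to D'$ is invertible if and only if $D(U)\to D'(U)$ is invertible in ordinary $E$-theory for every open $U\subset\Omega$.

\medskip
If $N$ is unlabelled and $D$ is labelled, we label $N\otimes D$ by the ideals $N\otimes D_\lambda$. By (1), this is functorial for $E$-theory in each variable, and the two functorialities commute.

Let $N\langle F\rangle$ be $N$ labelled by the ideal $N$ for $\lambda\in F$ and by $0$ for $\lambda\notin F$. Up to equivalence, an asymptotic morphism over $\Omega$ from $N\langle F\rangle$ to $D$ is an ordinary one from $N$ to $D_F$. Therefore
\begin{equation}\label{cell}
E_*(\C\langle F\rangle,D)\cong K_*(D_F)
\end{equation}
naturally in $D$. A {\em cell} with label $F$ is an object isomorphic to $\C\langle F\rangle$ or to its suspension.

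\st{1.3 Notation} Let $H$ be nuclear, and let $(H_F)_F$ be any family of ideals of $H$. Put
\[
H[D]=\sum_F H_F\otimes D_F\subset H\otimes D .
\]
If $D'$ is an ideal of $D$ with the induced labelling, then $H[D]\cap(H\otimes D')=H[D']$, since intersections of ideals are products. So $H[-]$ preserves extensions. It also commutes with direct sums and with tensoring by unlabelled algebras. It thus induces an exact functor from $\EE$ to ordinary $E$-theory, compatible with coproducts and with external products. For a morphism $f$ we write $f_*$ for the induced map on $K_*(H[-])$.

If $A$ is exhaustively labelled, then by 0.2 (2) every ideal of $H\otimes A$ is $H[A]$ for some family $(H_F)$. If moreover $B_\lambda=\Phi(A_\lambda)$, then $\Phi(H[A])=H[B]$.

One case will occur repeatedly. Given ideals $L_\lambda$ of $H$, all but finitely many equal to $H$, put
\begin{equation}\label{marked}
H[D]=\bigcap_\lambda\,(L_\lambda\otimes D+H\otimes D_\lambda).
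\end{equation}
Expanding this intersection as a product shows that it has the form above.

\medskip
Let $\BB$ be the class of labelled algebras $D$ such that every $D_F$ is $E$-equivalent to a commutative $C^*$-algebra. It is closed under cones and countable coproducts. It contains the cells, and it contains every labelled algebra in $\CC$.

\st{1.4 Lemma} Let $D,D'\in\BB$ and $f\in E(D,D')$. If $f_*:K_*(D_F)\to K_*(D'_F)$ is bijective for all $F$, then $f$ is invertible.

\pf Let $C$ be a cone of $f$. By the UCT, each $C(\Omega_F)$ is zero in $E$-theory. The sets $\Omega_F$ are closed under finite intersections. By Mayer--Vietoris and induction, $C(U)$ is zero whenever $U$ is a finite union of them. By the Milnor sequence for direct limits, the same holds for all open $U$. Apply 1.2 (3). \QED

\st{1.5 Definition} A {\em model} of $A\in\BB$ is a sequence $T_1\to T_2\to\cdots$ in $\EE$, with $T_k\in\BB$, together with compatible morphisms $a_k\in E(T_k,A)$ which induce isomorphisms $\varinjlim K_*((T_k)_F)\cong K_*(A_F)$ for all $F$.

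\st{1.6 Lemma} Let $(T_k,a_k)$ be a model of $A$. There is an exact triangle
\begin{equation}\label{tel}
\bigoplus_kT_k\xrightarrow{\;1-\mathrm{shift}\;}\bigoplus_kT_k\xrightarrow{\;(a_k)\;}A\xrightarrow{\;\delta\;}\bigoplus_kST_k .
\end{equation}
Consequently:

(1) For any compatible morphisms $b_k\in E(T_k,B)$, there is $f\in E(A,B)$ with $fa_k=b_k$ for all $k$.

(2) $K_*(H[A])=\varinjlim K_*(H[T_k])$ for every functor $H[-]$ as in 1.3.

\pf Let $T_\infty\in\BB$ be a cone of $1-\mathrm{shift}$. The long exact sequences show that (1) and (2) hold with $T_\infty$ in place of $A$. So the $a_k$ define a morphism $T_\infty\to A$. It is bijective on each group $K_*((-)_F)$, and hence invertible by Lemma 1.4. \QED

\st{1.7 Proposition} Let $A,B\in\CC$ be of the same kind, and let $\Phi$ be an isomorphism of their ideal lattices. Label $A$ exhaustively, and put $B_\lambda=\Phi(A_\lambda)$.

(1) Suppose $f\in E(A,B)$ induces bijections $K_*(A_F)\to K_*(B_F)$, and that $f_*[1]=[1]$ in the unital case. Then $f=[\varphi]$ for an isomorphism $\varphi:A\to B$ inducing $\Phi$.

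(2) Let $(T_k,a_k)$ be a model of $A$. If $\varphi$ and $\psi$ are isomorphisms inducing $\Phi$, and $[\varphi]a_k=[\psi]a_k$ for all $k$, then $\varphi$ and $\psi$ are approximately unitarily equivalent.

\pf Put $X=\Prim A$ and $\N^+=\N\cup\{\infty\}$. Using $\Phi$, regard $B$ and $B'=C(\N^+)\otimes B$ as algebras over $X$. Every open subset of $X$ is the preimage of an open subset of $\Omega$. So, for these algebras, $E$-theory over $\Omega$ is by definition the same as $E$-theory over $X$. We quote three results. A homomorphism $\theta$ on $A$ is called {\em $X$-full} if $\theta(a)$ generates the ideal attached to $U$ whenever $a$ generates $A(U)$.

(a) The natural map $KK(X;D,D')\to E(X;D,D')$ is bijective when $D$ and $D'$ are nuclear algebras over $X$ and the action on $D$ is continuous \cite{G1}. This applies when $D$ is $A$ or $B$.

(b) Every invertible element of $KK(X;A,B)$, preserving $[1]$ in the unital case, is the class of an isomorphism over $X$ \cite[Theorem G]{G2}.

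(c) Every element of $KK(X;A,B')$ is the class of an $X$-full homomorphism. Two $X$-full homomorphisms $A\to B$ with the same class are asymptotically unitarily equivalent. In the unital case, classes are to preserve $[1]$ and homomorphisms are to be unital. These are cases of Theorems E and F of \cite{G2}. Indeed, $A$ is nuclear, $B$ and $B'$ are $\OO_\infty$-stable, and the action $U\mapsto C(\N^+)\otimes B(U)$ preserves suprema and compact containment.

Part (1) follows from Lemma 1.4, (a) and (b).

For (2), put $z=[\psi]-[\varphi]$. By (\ref{tel}) we have $z=g\delta$ for some family $g=(g_k)$ with $g_k\in E(ST_k,B)$. A family with finitely many nonzero terms factors through the suspension of $1-\mathrm{shift}$, as one sees by solving downwards from the last nonzero term. So changing finitely many $g_k$ does not change $g\delta$.

Let $g'_k\in E(ST_k,C_0(\N)\otimes B)$ be the sum of copies of $g_k$ placed in the coordinates $n\le k$. Let $w\in E(A,B')$ be the image of $(g'_k)_k\circ\delta$. Evaluating $w$ at any $n\in\N$ gives $z$, and evaluating at $\infty$ gives $0$. Hence $[1\otimes\psi]-w$ has value $[\varphi]$ at each $n\in\N$, and value $[\psi]$ at $\infty$. In the unital case it preserves $[1]$, since elements of $K_0(B')$ are determined by their evaluations.

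Represent this class by an $X$-full homomorphism $\theta:A\to B'$, using (a) and (c). Its evaluations $\theta_n$ are $X$-full. By (c), $\theta_n$ is approximately unitarily equivalent to $\varphi$ for $n\in\N$, and $\theta_\infty$ is approximately unitarily equivalent to $\psi$. Since $\theta_n\to\theta_\infty$ pointwise, (2) follows. \QED

\section{Convolution operators}

In this section we define the invariant of Theorem A. We then show that it determines the morphisms out of a building block, at the cost of slightly shrinking the labels.

Throughout, $\MM$ is a set of closed connected Riemannian spin$^c$ manifolds which contains the point. For $M\in\MM$ we write $[M]\in KK_{\dim M}(C(M),\C)$ for the fundamental class. An ideal $\II$ of $C(M)\otimes A$ has fibres $\II_s\subset A$, and consists of all $a$ with $a(s)\in\II_s$ for every $s$.

\st{2.1 Definition} Let $M,M'\in\MM$, and let $\II\subset C(M)\otimes A$ and $\JJ\subset C(M')\otimes A$ be ideals. An open set $W\subset M\times M'$ is {\em allowed} if $\II_s\subset\JJ_t$ for all $(s,t)\in W$. There is then a homomorphism
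\[
\mu_W:C_0(W)\otimes\II\to C(M)\otimes\JJ,\qquad \mu_W(h\otimes a)(s,t)=h(s,t)a(s).
\]
{\em Convolution} with a kernel $\kappa\in KK_*(\OO_m,\OO_n\otimes C_0(W))$ is the composite
\[
K_*(\OO_m\otimes\II)\xrightarrow{\kappa}K_*(\OO_n\otimes C_0(W)\otimes\II)
\xrightarrow{\mu_W}K_*(\OO_n\otimes C(M)\otimes\JJ)\xrightarrow{[M]}K_*(\OO_n\otimes\JJ).
\]
The invariant $K^\MM(A)$ consists of the ideal lattice of $A$, all the groups $K_*(\OO_m\otimes\II)$ with $2\le m\le\infty$, and all convolutions. An isomorphism $K^\MM(A)\to K^\MM(B)$ is a lattice isomorphism $\Phi$ together with graded isomorphisms
\[
\eta:K_*(\OO_m\otimes\II)\to K_*(\OO_m\otimes\Phi(\II))
\]
which commute with the convolutions. The class of the unit is taken in $K_0(\OO_\infty\otimes A)=K_0(A)$. We write $\Kpt$ when $\MM=\{\mathrm{pt}\}$, and $\Kcirc$ when $\MM=\{\mathrm{pt},S^1\}$.

\medskip
The group $K_*(\OO_m\otimes\II)$ is $K$-theory with coefficients in $\Z/(m-1)$, or in $\Z$ when $m=\infty$. So $\Kpt(A)$ is the total $K$-theory \cite{DL} of the ideals of $A$, with the coefficient and Bockstein operations and the maps induced by inclusions.

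\st{2.2 Notation} We need two standard dualities.

(1) There are homogeneous classes $\theta_m\in K_*(\OO_m\otimes\OO_m)$ and $\omega_m\in KK_*(\OO_m\otimes\OO_m,\C)$ with $(\omega_m\otimes\id)(\id\otimes\theta_m)=\pm\id$ in $KK(\OO_m,\OO_m)$. For finite $m$ see \cite{KP}. For $m=\infty$ use the $KK$-equivalence with $\C$.

(2) Let $\varepsilon>0$ be less than the injectivity radius of $M$, and put $\Delta=\{(s,t):d(s,t)<\varepsilon\}$. The Thom class $\tau\in K_*(C_0(\Delta))$ of the diagonal, pushed into $K_*(C(M)\otimes C(M))$, satisfies $([M]\otimes\id)(\tau)=\pm[1]$. This is functoriality of Gysin maps \cite{CS}, applied to the diagonal followed by a projection.

\medskip
A {\em block} is given by $M$, $m$, $\varepsilon$ as above, and open sets $U_\lambda\subset M$, all but finitely many empty. Let $U^+_\lambda$ be the open $\varepsilon$-neighbourhood of $U_\lambda$. Let $T^-$ and $T^+$ be $\OO_m\otimes C(M)$ labelled by the ideals belonging to $U_\lambda$ and to $U_\lambda^+$ respectively. Let $j:T^-\to T^+$ be the identity map. For labelled $D$, put
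\[
R(D)=\{r\in C(M,D):\ r(s)\in D_\lambda\text{ whenever }s\in U_\lambda\},
\qquad G(D)=K_*(\OO_m\otimes R(D)).
\]
The functor $R$ has the form (\ref{marked}). For homogeneous $x\in G(D)$, define $\beta(x)\in E_*(T^-,D)$ to be the composite
\begin{equation}\label{beta}
T^-\xrightarrow{\id\otimes x}T^-\otimes\OO_m\otimes R(D)\xrightarrow{\omega_m}C(M)\otimes R(D)
\xrightarrow{g\otimes r\mapsto gr}C(M)\otimes D\xrightarrow{[M]}D .
\end{equation}
The first three algebras are labelled by the sets $U_\lambda$, and the last two by the ideals $D_\lambda$. The multiplication map is equivariant by the definition of $R(D)$. By 1.2 (1), $\beta$ is natural on $\EE$.

\st{2.3 Lemma} There is a homogeneous $\Theta\in G(T^+)$ such that $\beta(f_*\Theta)=\pm fj$ for all $D$ and all homogeneous $f\in E_*(T^+,D)$. The sign depends only on the block and the degree of $f$.

\pf If $h\in C_0(\Delta)$ and $s\in U_\lambda$, then $h(s,\cdot)\in C_0(U^+_\lambda)$. So $\OO_m\otimes C_0(\Delta)\subset R(T^+)$. Let $\Theta$ be the image of $\theta_m\times\tau$. By naturality, it is enough to show that $\beta(\Theta)=\pm j$.

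By 2.2 (1), the Cuntz algebra factors in (\ref{beta}) contribute $\pm\id$. What remains is
\[
C(M)\xrightarrow{\id\otimes\tau}C(M)\otimes C_0(\Delta)\xrightarrow{\;p_0\;}C(M)\otimes C(M)\xrightarrow{[M]\otimes\id}C(M),
\]
where $p_0(g\otimes h)(s,t)=g(s)h(s,t)$. The target of $p_0$ is labelled by the sets $M\times U^+_\lambda$. For $(s,t)\in\Delta$, let $\gamma_{s,t}:[0,1]\to M$ be the shortest geodesic from $s$ to $t$, and put
\[
p_r(g\otimes h)(s,t)=g(\gamma_{s,t}(r))\,h(s,t).
\]
If $\gamma_{s,t}(r)\in U_\lambda$ then $t\in U_\lambda^+$. So this is a homotopy of equivariant homomorphisms. The map $p_1$ multiplies by $g$ in the variable $t$, and hence commutes with applying $[M]$ in the variable $s$. The composite is therefore $j$ multiplied by $([M]\otimes\id)(\tau)=\pm[1]$. \QED

\st{2.4 Lemma} Let $H=C(M')$ with $M'\in\MM$, let $H_F=C_0(V_F)$ be any family of ideals, and let $\xi\in K_*(\OO_n\otimes H[T^-])$ be homogeneous. On each homogeneous component, the map
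\[
G(D)\to K_*(\OO_n\otimes H[D]),\qquad x\mapsto\beta(x)_*\xi,
\]
is a convolution whose kernel does not depend on $D$.

\pf Put $U_F=\bigcap_{\lambda\in F}U_\lambda$, with $U_\emptyset=M$, and $W=\bigcup_FU_F\times V_F$. Then $H[T^-]=\OO_m\otimes C_0(W)$. If $(s,t)\in U_F\times V_F$, then $R(D)_s\subset D_F\subset H[D]_t$. So $W$ is allowed.

Pairing the factor $\OO_m$ of $\xi$ with a second copy of $\OO_m$, by means of $\omega_m$, turns $\xi$ into a class $\kappa\in KK_*(\OO_m,\OO_n\otimes C_0(W))$. Now apply $\OO_n\otimes H[-]$ to (\ref{beta}). The first two arrows take $\xi$ to
\[
\pm(\kappa\otimes\id)(x)\in K_*(\OO_n\otimes C_0(W)\otimes R(D)).
\]
The third arrow becomes $\mu_W$, and the fourth becomes $[M]$. The sign depends only on degrees, and can be absorbed in $\kappa$. \QED

\st{2.5 Definition} An {\em $\MM$-model} is a model of the form
\[
T_1^-\xrightarrow{j_1}T_1^+\xrightarrow{t_1}T_2^-\xrightarrow{j_2}T_2^+\xrightarrow{t_2}\cdots,
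\]
in which each arrow $j_k$ is isomorphic in $\EE$ to a finite direct sum of maps $j$ of blocks and suspensions of such maps.

An {\em $\MM$-limit} is a direct limit of finite direct sums of algebras $C(Y)\otimes N$. Here $Y$ is a retract of a manifold in $\MM$, and $N$ is a UCT Kirchberg algebra with finitely generated $K$-theory.

\st{2.6 Lemma} Let $A$ be an $\MM$-limit. Then $A\in\CC$, and:

(1) For every labelling, $A$ has an $\MM$-model.

(2) If every ideal of $A$ is generated by projections, then $A$ has a $\{\mathrm{pt}\}$-model for some exhaustive labelling.

\pf Write $A=\varinjlim(A_k,\varphi_k)$. If $Y$ is a retract of $M$, the identity of $C(Y)$ factors through $C(M)$. So we may assume that every $Y$ belongs to $\MM$. Direct limits preserve nuclearity and $\OO_\infty$-stability \cite{TW}. Each ideal of $A$ is a limit of finite sums of algebras $C_0(U)\otimes N$, so it satisfies the UCT. Thus $A\in\CC$.

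In both parts we use the following consequence of the UCT. An algebra in the UCT class with finitely generated $K$-theory is $KK$-equivalent to a finite direct sum of algebras $\OO_m$ and $S\OO_m$, with $2\le m\le\infty$.

(1) Let $I_{k,\lambda}\subset A_k$ be the preimage of $A_\lambda$. It corresponds to an open subset $Z_{k,\lambda}$ of the compact Hausdorff space $\Prim A_k$. Call an ideal of $A_k$ {\em $\lambda$-small} if its open set has closure inside $Z_{k,\lambda}$. Finite sums of $\lambda$-small ideals are $\lambda$-small. Also $I_{k,\lambda}$ is the sum of an increasing sequence $(I_{k,\lambda}^{(r)})_r$ of $\lambda$-small ideals.

We claim that $\varphi_k$ maps each $\lambda$-small ideal into a $\lambda$-small ideal. It suffices to consider an ideal $C_0(U)\otimes N$ of a single summand. Choose a nonzero projection $p\in N$, and choose $f\in C_0(Z_{k,\lambda})$, supported in that summand, with $0\le f\le1$ and $f=1$ on $U$. The ideal is generated by the elements $g\otimes p$ with $g\in C_0(U)$, and $f\otimes p$ acts as a unit on them. So its image vanishes outside the set $\{y:\|\varphi_k(f\otimes p)(y)\|=1\}$. This set is compact and lies in $Z_{k+1,\lambda}$, which proves the claim.

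We now label $A_k$ in two ways, by induction on $k$. For $\lambda>k$, both labels are $0$. For $\lambda\le k$, let $(T_k^-)_\lambda$ be a $\lambda$-small ideal containing the image of $(T_{k-1}^+)_\lambda$ and the images of $I_{i,\lambda}^{(k)}$ for all $i\le k$. Obtain $(T_k^+)_\lambda$ by passing to an $\varepsilon_k$-neighbourhood. Here $\varepsilon_k$ is less than the injectivity radii, and so small that these finitely many ideals remain $\lambda$-small.

All maps in the resulting sequence, and the maps to $A$, are equivariant. The images of the ideals $(T_k^-)_\lambda$ have dense union in $A_\lambda$. Taking products of ideals gives $A_F=\varinjlim(T_k^-)_F$. So we have a model. Decomposing each $N$ up to $KK$-equivalence shows that it is an $\MM$-model.

(2) Label $A$ by the ideals generated by a single projection. There are countably many, and the labelling is exhaustive. Let $T_k$ be $A_k$ labelled as follows. For $\lambda\le k$, the ideal $(T_k)_\lambda$ is the sum of those summands $C(M)\otimes N$ which map into $A_\lambda$. For $\lambda>k$ it is $0$.

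Each summand is generated by a projection. Since the manifolds are connected, each projection in $A_{k+1}$ generates a sum of summands. So $\varphi_k$ is equivariant. A projection generating $A_\lambda$ is equivalent to the image of a projection in some $A_k$, whence $A_\lambda=\varinjlim(T_k)_\lambda$. As in (1), we have a model. Each summand of $T_k$ has the form $(C(M)\otimes N)\langle F\rangle$. It is therefore isomorphic in $\EE$ to a finite sum of objects $\OO_m\langle F\rangle$ and their suspensions. Take $T_k^-=T_k^+=T_k$. \QED

\section{Duality for test algebras}

An arbitrary algebra in $\CC$ comes with no building blocks, so we approximate it in $\EE$ by objects made of finitely many cells. The purpose of this section is to show that $\Kfin$ determines the morphisms out of these objects. The main point is that every morphism between them is accounted for by homomorphisms between test algebras.

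\st{3.1 Definition} The invariant $\Kfin(A)$ consists of the ideal lattice of $A$ and the groups $K_0(\II)$, for all test algebras $H$ and all ideals $\II\subset H\otimes A$. Its operations are the maps $\rho_*:K_0(\II)\to K_0(\JJ)$, for homomorphisms $\rho$ of test algebras with $(\rho\otimes\id)(\II)\subset\JJ$. By 0.2 (2), this condition is preserved by lattice isomorphisms.

An isomorphism $\Kfin(A)\to\Kfin(B)$ is a lattice isomorphism $\Phi$ together with isomorphisms $\eta:K_0(\II)\to K_0(\Phi(\II))$ which commute with all $\rho_*$. The class of the unit is taken in $K_0(\KK\otimes A)$.

\medskip
A morphism of $\EE$ whose cone is a cell will be called a {\em cell attachment}. Let $\TT\subset\BB$ be the class of objects obtained from $0$ by finitely many cell attachments. By the octahedral axiom, a morphism whose cone lies in $\TT$ is, up to isomorphism, a finite composite of cell attachments.

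A {\em marked} test algebra is a test algebra $H$ with ideals $L_\lambda$, all but finitely many equal to $H$. In this section $H[D]$ is always given by (\ref{marked}). A homomorphism $H'\to H$ is {\em marked} if it maps each $L'_\lambda$ into $L_\lambda$. It then maps $H'[D]$ into $H[D]$.

Put $H^F=H/\sum_{\lambda\in F}L_\lambda$. The quotient map takes $H[D]$ into $H^F\otimes D_F$. This gives a pairing, natural in $D$,
\[
\langle\ ,\ \rangle:KK_*(H^F,\C)\times K_0(H[D])\to K_*(D_F).
\]

\st{3.2 Definition} A {\em dual} of a marked test algebra $H$ is a pair $(T,\xi)$, with $T\in\TT$ and $\xi\in K_0(H[T])$, such that:

(D1) The map $E_*(T,D)\to K_*(H[D])$, $f\mapsto f_*\xi$, is bijective for every labelled $D$.

(D2) The map $KK_*(H^F,\C)\to K_*(T_F)$, $c\mapsto\langle c,\xi\rangle$, is bijective for every $F$.

\medskip
We construct duals one simple subquotient at a time. Let $H'$ be marked, and let $J$ be a minimal nonzero ideal. Let $\pi:H'\to H=H'/J$ be the quotient map, and mark $H$ by the ideals $\pi(L'_\lambda)$. Put $F_0=\{\lambda:J\cap L'_\lambda=0\}$; for all other $\lambda$ we have $J\subset L'_\lambda$. Reading (\ref{marked}) as a product of ideals, we obtain a natural extension
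\begin{equation}\label{ext1}
0\to J\otimes D_{F_0}\xrightarrow{\iota}H'[D]\xrightarrow{\pi}H[D]\to0 .
\end{equation}
Write $\partial$ for its boundary map. If $F\not\subset F_0$, then $H'^F=H^F$. If $F\subset F_0$, there is an extension
\begin{equation}\label{ext2}
0\to J\to H'^F\to H^F\to0,
\end{equation}
and (\ref{ext1}) maps to the tensor product of (\ref{ext2}) with $D_F$.

Let $Q$ be a cell with label $F_0$, of the parity for which $K_0(J\otimes Q_{F_0})\cong\Z$, and let $g$ generate this group. The algebra $J$ is $KK$-equivalent to $\C$ or to $S\C$. So (\ref{cell}) shows that
\begin{equation}\label{gen}
E_*(Q,D)\to K_*(J\otimes D_{F_0}),\qquad h\mapsto h_*g,
\end{equation}
is bijective for all $D$.

\st{3.3 Lemma} In this situation, let $(T,\xi)$ be a dual of $H$. Let $T\xrightarrow{i}T'\xrightarrow{q}Q$ be an exact triangle whose connecting morphism $\delta\in E_1(Q,T)$ satisfies $\delta_*g=\pm\partial\xi$. Then there is $\xi'$ such that $(T',\xi')$ is a dual of $H'$ and $\pi_*\xi'=i_*\xi$.

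\pf By 1.2 (2), we may assume that $0\to T\to T'\to Q\to0$ is an extension of labelled algebras. Let $\partial':K_0(J\otimes Q_{F_0})\to K_1(J\otimes T_{F_0})$ be the resulting boundary map. It equals $\pm\delta_*$. Changing the sign of $g$ if necessary, we have $\partial\xi+\partial'g=0$.

The ideals $H'[T]$ and $J\otimes T'_{F_0}$ of $H'[T']$ have intersection $J\otimes T_{F_0}$. Their sum $Z$ therefore fits into an extension
\[
0\to J\otimes T_{F_0}\to Z\to H[T]\oplus(J\otimes Q_{F_0})\to0 .
\]
The boundary of $(\xi,g)$ is $\partial\xi+\partial'g=0$. Lift $(\xi,g)$ to $K_0(Z)$, and let $\xi'$ be the image of the lift in $K_0(H'[T'])$. We then have
\begin{equation}\label{three}
\pi_*\xi'=i_*\xi,\qquad q_*\xi'=\iota_*g,\qquad\partial\xi=\pm\delta_*g .
\end{equation}

For (D1), consider the periodic exact sequences
\[
\begin{array}{ccccccc}
E_*(Q,D)&\to&E_*(T',D)&\to&E_*(T,D)&\to&E_{*+1}(Q,D)\\
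\downarrow&&\downarrow&&\downarrow&&\downarrow\\
K_*(J\otimes D_{F_0})&\to&K_*(H'[D])&\to&K_*(H[D])&\to&K_{*+1}(J\otimes D_{F_0}).
\end{array}
\]
The vertical maps are evaluation on $g$, $\xi'$, $\xi$ and $g$. The three squares commute up to sign, by the second, first and third relations in (\ref{three}) respectively. Now apply the five lemma, using (\ref{gen}) and (D1) for $H$.

For (D2), suppose first that $F\not\subset F_0$. Then $H'^F=H^F$ and $K_*(Q_F)=0$, so the claim follows from $\pi_*\xi'=i_*\xi$. Now let $F\subset F_0$. All algebras in (\ref{ext2}) are nuclear, so we have exact sequences
\[
\begin{array}{ccccccc}
KK_*(H^F,\C)&\to&KK_*(H'^F,\C)&\to&KK_*(J,\C)&\to&KK_{*+1}(H^F,\C)\\
\downarrow&&\downarrow&&\downarrow&&\downarrow\\
K_*(T_F)&\to&K_*(T'_F)&\to&K_*(Q_F)&\to&K_{*+1}(T_F).
\end{array}
\]
The vertical maps are the pairings with $\xi$, $\xi'$, $g$ and $\xi$. The third is bijective, because $Q_{F_0}\to Q_F$ is an $E$-equivalence.

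The first two squares commute by the first two relations in (\ref{three}). For the last square, let $e\in KK_1(H^F,J)$ be the class of (\ref{ext2}), and let $c\in KK_*(J,\C)$. Naturality of boundary maps gives, in $K_*(T_F)$,
\[
\langle c\circ e,\xi\rangle=\pm(c\otimes\id)(\partial\xi)=\pm(c\otimes\id)(\delta_*g)=\pm\delta_*(c\otimes\id)(g).
\]
So the five lemma applies again. \QED

\st{3.4 Proposition} (1) Every marked test algebra has a dual.

(2) Let $(T,\xi)$ be a dual of $H$, and let $i:T\to T'$ have cone in $\TT$. Then there are a marked test algebra $H'$, a marked homomorphism $\pi:H'\to H$, and a dual $(T',\xi')$ of $H'$, with $\pi_*\xi'=i_*\xi$. In particular, taking $H=0$, every object of $\TT$ occurs in a dual.

\pf (1) Use induction on the number of primitive ideals. By (\ref{gen}), a morphism $\delta$ as in Lemma 3.3 always exists.

(2) We may assume that the cone of $i$ is a single cell $Q$. Let $F_0$ be its label, and let $\delta$ be the connecting morphism. Choose $J\in\{\KK,\PP\}$ with $K_0(J\otimes Q_{F_0})\cong\Z$, and a generator $g$ of this group. By (D2), there is $e\in KK_1(H^{F_0},J)$ which takes the image of $\xi$ in $K_0(H^{F_0}\otimes T_{F_0})$ to $\delta_*g$. Since $H^{F_0}$ is nuclear and $J$ is stable, $e$ is the class of an extension
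\[
0\to J\to H_0\to H^{F_0}\to0 .
\]

Let $H'\subset H\oplus H_0$ be the pullback over $H^{F_0}$, and let $\pi$ be the projection to $H$. Then $H'$ is a test algebra and $\ker\pi=J$. Put $L'_\lambda=L_\lambda\oplus0$ for $\lambda\in F_0$, and $L'_\lambda=\pi^{-1}(L_\lambda)$ otherwise. Then $J\cap L'_\lambda=0$ exactly when $\lambda\in F_0$, and $H'^{F_0}=H_0$. Comparing (\ref{ext1}) with (\ref{ext2}) for $F=F_0$ gives $\partial\xi=\pm\delta_*g$. Apply Lemma 3.3. \QED

\st{3.5 Proposition} Let $(\Phi,\eta):\Kfin(A)\to\Kfin(B)$ be an isomorphism. Label $A$, and put $B_\lambda=\Phi(A_\lambda)$. There are isomorphisms $\eta_T:E(T,A)\to E(T,B)$, natural in $T\in\TT$, such that
\begin{equation}\label{etaT}
\eta_T(h)_*\xi=\eta(h_*\xi)
\end{equation}
whenever $(T,\xi)$ is a dual of a marked test algebra.

\pf For a given dual, (\ref{etaT}) defines an isomorphism $\eta_{T,\xi}$, by (D1). Let $(T,\xi)$ and $(T',\xi')$ be duals of $H$ and $H'$, let $f\in E(T,T')$, and let $h\in E(T',A)$. We show that
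\[
\eta_{T,\xi}(hf)=\eta_{T',\xi'}(h)f .
\]
This proves naturality. With $f=\id$, it also proves independence of the choices.

The pair $(T\oplus T',\xi\oplus\xi')$ is a dual of $H\oplus H'$. The morphism $(f,\id):T\oplus T'\to T'$ has cone $ST\in\TT$. Proposition 3.4 (2) provides $H''$ with a dual $(T',\xi'')$, and marked homomorphisms $\rho:H''\to H$ and $\rho':H''\to H'$, such that
\[
\rho_*\xi''=f_*\xi,\qquad\rho'_*\xi''=\xi' .
\]
Put $h'=\eta_{T',\xi''}(h)$, so that $h'_*\xi''=\eta(h_*\xi'')$. Applying $\rho'_*$ gives $h'_*\xi'=\eta(h_*\xi')$, that is, $h'=\eta_{T',\xi'}(h)$. Applying $\rho_*$ gives $(h'f)_*\xi=\eta((hf)_*\xi)$, that is, $h'f=\eta_{T,\xi}(hf)$. \QED

\st{3.6 Lemma} Every $A\in\BB$ has a model with all $T_k\in\TT$.

\pf Start with $T_1=0$, and use two kinds of steps, both based on (\ref{cell}).

Given a homogeneous $x\in K_*(A_F)$, add to $T_k$ a cell with label $F$ as a direct summand, and map it to $A$ by $x$. Then $x$ is in the image of $K_*((T_{k+1})_F)$.

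Given a homogeneous $z$ in the kernel of $K_*((T_k)_F)\to K_*(A_F)$, let $T_{k+1}$ be the cone of the morphism from a cell which represents $z$. Then $a_k$ extends over $T_{k+1}$, and $z$ maps to zero there.

There are countably many sets $F$, and all the groups are countable. So we can order the steps in such a way that every $x$, and the image of every $z$ arising at any stage, is eventually treated. \QED

\st{3.7 Lemma} Let $A$ have an exhaustive labelling whose set of labels contains $0$ and is closed under finite sums. Let $H$ be a test algebra. Every ideal of $H\otimes A$ is the sum of a directed family of ideals $H[A]$ coming from markings of $H$.

\pf Let $Y=\Prim H$, and let $U_y$ be the smallest open set containing $y\in Y$. By 0.2 (2), an ideal $\II$ of $H\otimes A$ is the same as a family of ideals $(I_y)_{y\in Y}$ of $A$, its {\em slices}, with $I_y\subset I_z$ whenever $z\in U_y$. The ideals contained in $\II$ all of whose slices are labels form a directed family with sum $\II$.

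Consider one of them, with slices $A_{\lambda(y)}$. Let $L_\lambda$ be the ideal of $H$ whose hull is the closure of $\{z:\lambda(z)=\lambda\}$. The point $y$ lies in this hull exactly when $\lambda=\lambda(z)$ for some $z\in U_y$. So the slice of (\ref{marked}) at $y$ is $\bigcap_{z\in U_y}A_{\lambda(z)}=A_{\lambda(y)}$. \QED

\section{Two homomorphisms}

Fix $n\ge1$ and $3\le m\le\infty$. In this section we construct two homomorphisms which are homotopic relative to any $n$ chains of ideals, but which a winding number keeps apart.

\st{4.1 Construction} Let $\Gamma$ be the graph with two vertices $v_0$ and $v_1$, joined by $n+1$ edges $e_0,\dots,e_n$. Let $h:\Gamma\to[0,1]$ be the height function, which identifies each edge with $[0,1]$ and has $h(v_i)=i$. Let $Y$ be the star with $n+1$ legs of length one, and call its tips $y_0,\dots,y_n$. Put
\[
C=C(\Gamma)\otimes\OO_m,\qquad D=C(Y)\otimes\OO_m .
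\]
When $n=1$, the space $\Gamma$ is a circle and $Y$ is an interval.

Let $\Sigma$ be the disjoint union of the $2(n+1)$ closed half edges of $\Gamma$. Suppose $y$ lies on the $j$-th leg, at distance $r$ from the centre. Define $\gamma_y:\Sigma\to\Gamma$ to shrink the two halves of $e_j$ towards their vertices by the factor $1-r$, and to be the inclusion on all other half edges. The map $\gamma_y$ depends continuously on $y$. Its range $Z_y$ contains every edge other than $e_j$, and $Z_{y_j}$ misses the interior of $e_j$.

Choose a nonunitary isometry $s\in\OO_m$, and put $q=1-ss^*$. Since $[q]=0$, the algebra $q\OO_mq$ contains a unital copy of $\OO_2$. Kirchberg's embedding theorem (see \cite[Chapter 6]{R2}) gives a unital embedding $\sigma$ of $C(\Sigma)\otimes\OO_m$ in this copy. For $v\in\Gamma$, define a unital injective homomorphism $\psi^v:C\to D$ by
\[
\psi^v(c)(y)=\sigma(c\circ\gamma_y)+s\,c(v)\,s^* .
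\]
Put $\psi_0=\psi^{v_0}$ and $\psi_1=\psi^{v_1}$.

\st{4.2 Lemma} We have $\psi_0^{-1}(I)=\psi_1^{-1}(I)$ for every ideal $I$ of $D$. If $\mathcal F$ is a finite set of ideals of $D$ which is a union of $n$ chains, then $\psi_0$ and $\psi_1$ are homotopic through homomorphisms which map $\psi_0^{-1}(I)$ into $I$ for every $I\in\mathcal F$.

\pf Both vertices lie in every $Z_y$. So $\psi_i(c)(y)=0$ exactly when $c$ vanishes on $Z_y$. This gives the first statement.

In each chain which contains a proper ideal, take the largest proper ideal, and choose a point of $Y$ at which it vanishes. At most $n$ points are chosen, and there are $n+1$ legs. So some edge $e_j$ lies in $Z_y$ for all the chosen points $y$.

If $I\in\mathcal F$ is proper and $\psi_0(c)\in I$, then $c$ vanishes on $e_j$. Hence $\psi^v(c)=\psi_0(c)\in I$ for all $v\in e_j$. For $I=D$ there is nothing to check. Moving $v$ along $e_j$ gives the homotopy. \QED

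\st{4.3 Lemma} Regard $\psi_0$ and $\psi_1$ as maps to $D\otimes\KK$ by the corner embedding. There is no sequence of automorphisms $\alpha_k$ of $D\otimes\KK$ with $\alpha_k\circ\psi_0\to\psi_1$ pointwise.

\pf Let $u_j\in C(\Gamma)$ be $\exp(2\pi ih)$ on $e_j$ and $1$ elsewhere. Then $u_0\cdots u_n=\exp(2\pi ih)$. Let $I_j\subset D\otimes\KK$ be the ideal of functions vanishing at $y_j$. Since $Y$ contracts to $y_j$, this ideal is contractible, and so is the group of unitaries in $1+I_j$.

Call a homomorphism $\psi:C\to D\otimes\KK$ {\em grounded} if $\psi(u_j-1)\in I_j$ for all $j$. For such a map, choose paths $w_j(r)$ of unitaries in $1+I_j$, running from $1$ to $1+\psi(u_j-1)$. The loop
\[
r\mapsto w_0(r)\cdots w_n(r)\exp(-2\pi ir\,\psi(h)),\qquad r\in[0,1],
\]
defines an element $\nu(\psi)\in K_1(SD\otimes\KK)\cong K_0(\OO_m)$. It does not depend on the paths, by contractibility.

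Suppose $\psi'$ is also grounded, and is sufficiently close to $\psi$ on $h$ and on the $u_j-1$. We may then use for $\psi'$ the paths
\[
w_j(r)\exp\bigl(r\log\bigl(w_j(1)^*(1+\psi'(u_j-1))\bigr)\bigr).
\]
The two loops are uniformly close, so $\nu(\psi')=\nu(\psi)$.

Both $\psi_0$ and $\psi_1$ are grounded, since $u_j-1$ vanishes on $Z_{y_j}$. The functions $h$ and $u_j-1$ vanish at $v_0$. So the loop for $\psi_0$ can be chosen in the unitization of the copy of $C(Y)\otimes\OO_2$, and $\nu(\psi_0)=0$. Next, $\psi_1(u_j-1)=\psi_0(u_j-1)$, while $\psi_1(h)=\psi_0(h)+ss^*$. The loop for $\psi_1$ thus has the additional factor $\exp(-2\pi ir\,ss^*)$. Hence $\nu(\psi_1)=\pm[1]$, which is nonzero because $m\ge3$.

Now suppose $\alpha_k\circ\psi_0\to\psi_1$. Homeomorphisms of $Y$ permute the tips, so $\alpha_k$ permutes the ideals $I_j$. If $\alpha_k(I_j)=I_i$ with $i\ne j$, then $\alpha_k(\psi_0(u_j-1))$ vanishes at $y_i$. But $\psi_1(u_j-1)(y_i)$ has norm $2$. So, for large $k$, the automorphism $\alpha_k$ fixes every $I_j$. Then $\alpha_k\circ\psi_0$ is grounded, and for large $k$ we get
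\[
\nu(\psi_1)=\nu(\alpha_k\circ\psi_0)=(\alpha_k)_*\nu(\psi_0)=0 .
\]
This is a contradiction. \QED

\section{The main results}

We treat direct limits first, then the whole class $\CC$, and finally the examples.

\st{5.1 Theorem} Let $A$ be a stable or unital $\MM$-limit. Then $K^\MM$ strongly classifies $A$. If every ideal of $A$ is generated by projections, then $\Kpt$ strongly classifies $A$.

\pf By Lemma 2.6, both statements follow if we show that $K^\MM$ strongly classifies every stable or unital $A\in\CC$ which has an $\MM$-model for an exhaustive labelling. Let $a_k^\pm\in E(T_k^\pm,A)$ be the morphisms of such a model. Let $(\Phi,\eta):K^\MM(A)\to K^\MM(B)$ be an isomorphism as in Definition 0.1, and put $B_\lambda=\Phi(A_\lambda)$.

{\em Step 1: The connecting maps are convolutions.} For each block of $j_k$, take the homogeneous component of $G(D)$ which corresponds under $\beta$ to $E_0(T^-,D)$, or to $E_1(T^-,D)$ if the block is suspended. Let $G_k(D)$ be the direct sum of these groups. Adjusting the signs of the classes $\Theta$ in Lemma 2.3, we obtain natural maps
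\[
E(T_k^+,D)\xrightarrow{\;\alpha_k\;}G_k(D)\xrightarrow{\;\beta_k\;}E(T_k^-,D),
\qquad\beta_k(\alpha_k(f))=fj_k .
\]
The components of $\alpha_k$ have the form $f\mapsto f_*\Theta$. Define
\[
c_k:G_{k+1}(D)\to G_k(D),\qquad c_k(x)=\alpha_k(\beta_{k+1}(x)t_k).
\]
Its components are $x\mapsto\beta_{k+1}(x)_*((t_k)_*\Theta)$. By Lemma 2.4, $c_k$ is a matrix of convolutions whose kernels do not depend on $D$. So $\eta$ commutes with $c_k$.

{\em Step 2: Construction of a morphism.} Put $x_k=\alpha_k(a_k^+)\in G_k(A)$. Then $\beta_k(x_k)=a_k^-$, and
\[
c_k(x_{k+1})=\alpha_k(a_{k+1}^-t_k)=x_k .
\]
Put $y_k=\eta(x_k)\in G_k(B)$ and $b_k=\beta_k(y_k)\in E(T_k^-,B)$. By Step 1 we have $c_k(y_{k+1})=y_k$. Therefore
\[
b_k=\beta_k(\alpha_k(b_{k+1}t_k))=b_{k+1}t_kj_k .
\]
Lemma 1.6 (1) gives $f\in E(A,B)$ with $fa_k^-=b_k$ for all $k$.

{\em Step 3: The morphism induces $\eta$.} Let $\JJ$ be an ideal of $C(M')\otimes A$, with $M'\in\MM$. Write $\JJ=H[A]$ as in 1.3, and let $z\in K_*(\OO_n\otimes\JJ)$ be homogeneous. By Lemma 1.6 (2), $z=(a_k^-)_*\xi$ for some $k$ and some $\xi\in K_*(\OO_n\otimes H[T_k^-])$. By Lemma 2.4, the map $c(x)=\beta_k(x)_*\xi$ is a finite sum of convolutions, with the same kernels for $A$ and for $B$. Since $z=c(x_k)$, we get
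\[
\eta(z)=c(y_k)=(b_k)_*\xi=f_*z .
\]
In particular, $f$ is bijective on each $K_*(A_F)$, and it preserves $[1]$ in the unital case. By Proposition 1.7 (1), it is the class of an isomorphism. This isomorphism induces $(\Phi,\eta)$.

{\em Step 4: Uniqueness.} If $\varphi$ is any isomorphism inducing $(\Phi,\eta)$, then
\[
[\varphi]a_k^-=[\varphi]\beta_k(x_k)=\beta_k(\varphi_*x_k)=b_k
\]
for all $k$. Apply Proposition 1.7 (2). \QED

\st{5.2 Corollary} (1) $\Kcirc$ strongly classifies every stable or unital direct limit of Cuntz-circle algebras. So does $\Kpt$, if every ideal of the limit is generated by projections.

(2) Let $A$ be a direct limit of finite direct sums of algebras $pM_r(C(Y))p$, with $Y$ a connected finite complex and $p$ a projection. Let $\MM$ contain a copy of every closed connected spin$^c$ manifold. Then $K^\MM$ strongly classifies $A\otimes\OO_\infty\otimes\KK$.

\pf (1) Points and intervals are retracts of the circle.

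(2) After tensoring with $\OO_\infty\otimes\KK$, the nonzero summands become $C(Y)\otimes\OO_\infty\otimes\KK$. The complex $Y$ is a retract of the double of a regular neighbourhood in Euclidean space. This double is a closed stably parallelizable manifold. \QED

A nonsimple limit may be neither stable nor unital. The following definition takes care of this.

\st{5.3 Definition} For a projection $e\in A$, let $\langle e\rangle$ be the pair consisting of the ideal $I$ generated by $e$ and the class $[e]\in K_0(I)$. The {\em scale} of $A$ is the set of all sequences $(\langle e_k\rangle)_k$, where the $e_k$ are mutually orthogonal projections whose partial sums form an approximate identity. It is nonempty for any direct limit of unital algebras.

\st{5.4 Corollary} Two direct limits $A$ and $B$ of Cuntz-circle algebras are isomorphic if and only if some isomorphism $\Kcirc(A)\to\Kcirc(B)$ takes an element of the scale of $A$ to an element of the scale of $B$. If every ideal of $A$ is generated by projections, the same holds with $\Kpt$.

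\pf Necessity is clear. Suppose that an isomorphism of invariants takes $(\langle e_k\rangle)$ to $(\langle f_k\rangle)$. The invariants do not change under stabilization. So Theorem 5.1 lifts it to an isomorphism $\varphi:A\otimes\KK\to B\otimes\KK$. Regard $A$ and $B$ as corners.

The projections $\varphi(e_k)$ and $f_k$ generate the same ideal, and have the same class in its $K_0$-group. They are zero or properly infinite, since $B$ is $\OO_\infty$-stable. By a theorem of Cuntz (see \cite[Section 4.1]{R2}), there is $v_k$ with $v_k^*v_k=\varphi(e_k)$ and $v_kv_k^*=f_k$.

Put $p_k=e_1+\cdots+e_k$, $q_k=f_1+\cdots+f_k$ and $w_k=v_1+\cdots+v_k$. The maps $a\mapsto w_k\varphi(a)w_k^*$ are compatible isomorphisms $p_kAp_k\to q_kBq_k$. They extend to an isomorphism $A\to B$. \QED

We now drop the assumption of a direct limit decomposition.

\st{5.5 Theorem} $\Kfin$ strongly classifies every stable or unital algebra in $\CC$.

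\pf Let $(\Phi,\eta):\Kfin(A)\to\Kfin(B)$ be an isomorphism as in Definition 0.1. Label $A$ as in Lemma 3.7, and put $B_\lambda=\Phi(A_\lambda)$. Choose a model $(T_k,a_k)$ with $T_k\in\TT$, by Lemma 3.6. By Proposition 3.5, the morphisms $b_k=\eta_{T_k}(a_k)$ are compatible. Lemma 1.6 (1) gives $f\in E(A,B)$ with $fa_k=b_k$ for all $k$.

Let $H$ be a marked test algebra, and let $(T,\xi)$ be a dual of it. By Lemma 1.6 (2) and (D1), each $z\in K_0(H[A])$ has the form $(a_kh)_*\xi$, for some $k$ and some $h\in E(T,T_k)$. Then
\[
\eta(z)=\eta_T(a_kh)_*\xi=(b_kh)_*\xi=f_*z .
\]
Take $H=\KK$ or $H=\PP$, with $L_\lambda=0$ for $\lambda\in F$ and $L_\lambda=H$ otherwise. Then $H[D]=H\otimes D_F$. It follows that $f$ is bijective on $K_0(A_F)$ and on $K_1(A_F)$, and that it preserves $[1]$ in the unital case.

By Proposition 1.7 (1), $f=[\varphi]$ for an isomorphism $\varphi$ inducing $\Phi$. The maps $\varphi_*$ and $\eta$ agree on all ideals which come from markings, and both commute with inclusions of ideals. By Lemma 3.7 and continuity of $K_0$, they agree on all ideals of $H\otimes A$.

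Finally, let $\psi$ be any isomorphism inducing $(\Phi,\eta)$. Choose $\xi_k$ so that $(T_k,\xi_k)$ is a dual. Then
\[
([\psi]a_k)_*\xi_k=\eta((a_k)_*\xi_k)=(b_k)_*\xi_k ,
\]
so $[\psi]a_k=b_k$ by (D1). Uniqueness follows from Proposition 1.7 (2). \QED

\st{5.6 Remark} The statement of Theorem 5.5 without the UCT hypothesis holds if and only if all separable nuclear $C^*$-algebras satisfy the UCT. One direction is immediate. Conversely, if the UCT fails for some such algebra, then by a theorem of Kirchberg (see \cite[Section 8.4]{R2}) there is a unital Kirchberg algebra $A\not\cong\OO_2$ with $K_*(A)=0$. The six term exact sequence shows that all groups in $\Kfin(A)$ vanish. So $\Kfin(A)\cong\Kfin(\OO_2)$.

\medskip
It remains to show that smaller invariants do not suffice. Let $P$ be a finite partially ordered set. A {\em $P$-system} is a $C^*$-algebra with an increasing family $(I_p)_{p\in P}$ of ideals. An {\em invariant of width $n$} is a homotopy invariant functor from $P$-systems to abelian groups which commutes with direct limits, where $P$ is a union of $n$ chains. For example, $K_*(I_2/I_1;\Z/k)$, for $I_1\subset I_2$, is an invariant of width one.

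\st{5.7 Theorem} Let $n\ge1$ and $3\le m\le\infty$, and let $C$ and $D$ be as in 4.1. There are unital algebras $A,B\in\CC$, both direct limits of finite direct sums of copies of $C$ and $D$, and an isomorphism $\Phi$ of their ideal lattices, with the following properties.

(1) For every invariant $L$ of width $n$ and every increasing family $(I_p)$ of ideals of $A$, there is an isomorphism
\[
L(A,(I_p))\cong L(B,(\Phi(I_p))).
\]
These isomorphisms commute with inclusions of families, with reindexing, and with natural transformations between such invariants. They preserve the class of the unit.

(2) $A\otimes\KK\not\cong B\otimes\KK$.

\pf For a sequence $\mathbf i=(i_k)$ of zeros and ones, let $A_{\mathbf i}$ be the direct limit of the algebras $A_k=C\oplus D^k$ under the maps
\[
(c,d_1,\dots,d_{k-1})\mapsto(c,d_1,\dots,d_{k-1},\psi_{i_k}(c)).
\]
It lies in $\CC$, as in Lemma 2.6. Concretely,
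\[
A_{\mathbf i}=\Bigl\{(c,(d_k))\in C\oplus\prod_kD:\ \|d_k-\psi_{i_k}(c)\|\to0\Bigr\}.
\]
Let $A$ come from the sequence $0,0,0,\dots$, and let $B$ come from the sequence $0,1,0,1,\dots$.

(1) An ideal $I$ of $A_{\mathbf i}$ is the same as a sequence of ideals $I^{(k)}\subset A_k$, each of which is the preimage of the next. By Lemma 4.2, this condition does not depend on $\mathbf i$. This defines $\Phi$.

For a family $(I_p)$, we have
\[
L(A_{\mathbf i},(I_p))=\varinjlim L\bigl(A_k,(I_p^{(k)})\bigr).
\]
Apply Lemma 4.2 to the components of the ideals $I_p^{(k)}$ in the last summand of $A_k$. It shows that the two possible maps $A_{k-1}\to A_k$ are homotopic as morphisms of $P$-systems. So the direct system of groups is the same for $A$ and for $B$, and this gives the isomorphism. All the maps listed in (1) are limits of maps defined at the finite stages, where they do not depend on $\mathbf i$. The class of the unit also comes from the finite stages.

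(2) We keep the notation $\psi_i$ for $\psi_i\otimes\id_\KK$. The algebra $A_{\mathbf i}$ is an extension of $C$ by $\bigoplus_kD$, and each copy of $D$ is a direct summand of it. So the connected components of its primitive ideal space are the copies of $Y$ and one copy of $\Gamma$. The spaces $Y$ and $\Gamma$ are not homeomorphic.

An isomorphism $A\otimes\KK\to B\otimes\KK$ must therefore map the $k$-th copy of $D\otimes\KK$ to the $\pi(k)$-th copy by an automorphism $\beta_k$, where $\pi$ is a permutation of $\N$. It also induces an automorphism $\alpha$ of $C\otimes\KK$. Let $(i_k)$ be the sequence defining $B$. For $c\in C\otimes\KK$, apply the isomorphism to the element with coordinates $\alpha^{-1}(c)$ and $d_k=\psi_0(\alpha^{-1}(c))$. We get
\[
\bigl\|\beta_k(\psi_0(\alpha^{-1}(c)))-\psi_{i_{\pi(k)}}(c)\bigr\|\to0 .
\]
Choose $k_r\to\infty$ and $l_r\to\infty$ with $i_{\pi(k_r)}=0$ and $i_{\pi(l_r)}=1$. Then $\beta_{l_r}\circ\beta_{k_r}^{-1}\circ\psi_0\to\psi_1$ pointwise. This contradicts Lemma 4.3. \QED

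\st{5.8 Corollary} (1) There are unital direct limits of even Cuntz-circle algebras which are not stably isomorphic, but have the same ideal lattice and the same total $K$-theory of all subquotients. The identification respects inclusions, quotient maps, boundary maps, coefficient and Bockstein operations, and the class of the unit.

(2) For every $n$, Theorem 5.5 becomes false if one uses only test algebras with at most $n$ primitive ideals.

\pf (1) Take $n=1$ and $m=4$ in Theorem 5.7. Boundary maps and coefficient operations are natural transformations between invariants of width one. The remaining maps are induced by inclusions of families.

(2) Take $A$ and $B$ from Theorem 5.7. If $H$ has at most $n$ primitive ideals, an ideal $\II$ of $H\otimes A$ is determined by at most $n$ slices, as in Lemma 3.7. The group $K_0(\II)$ is an invariant of width $n$ of these slices. The preimage of $\II$ in $H\otimes A_k$ equals that of $\Phi(\II)$. So each operation $\rho_*$ is the limit of the same maps at the finite stages for $A$ and for $B$. The restricted invariants of $A$ and $B$ are therefore isomorphic. \QED

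\begin{thebibliography}{ADPS}

\bibitem[Ad]{Ad} J. F. Adams, {\em A variant of E. H. Brown's representability theorem}, Topology 10 (1971).

\bibitem[ALL]{ALL} Q. An, C. Li and Z. Liu, {\em A latticed total $K$-theory}, arXiv:2408.15941.

\bibitem[ADPS]{ADPS} R. Antoine, M. Dadarlat, F. Perera and L. Santiago, {\em Recovering the Elliott invariant from the Cuntz semigroup}, Trans. Amer. Math. Soc. 366 (2014).

\bibitem[ARR]{ARR} S. E. Arklint, G. Restorff and E. Ruiz, {\em Classification of real rank zero, purely infinite $C^*$-algebras with at most four primitive ideals}, arXiv:1405.0672.

\bibitem[BD]{BD} R. Bentmann and M. Dadarlat, {\em One-parameter continuous fields of Kirchberg algebras with rational $K$-theory}, arXiv:1306.1691.

\bibitem[BK]{BK} R. Bentmann and M. K\"ohler, {\em Universal coefficient theorems for $C^*$-algebras over finite topological spaces}, arXiv:1101.5702.

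\bibitem[Bl1]{Bl1} B. Blackadar, {\em $K$-Theory for Operator Algebras}, 2nd ed., Cambridge Univ. Press, 1998.

\bibitem[Bl2]{Bl2} B. Blackadar, {\em Operator Algebras}, Springer, 2006.

\bibitem[Bu]{Bu} U. Bunke, {\em $E$-theory of $X$-$C^*$-algebras and functor formalisms}, arXiv:2605.19863.

\bibitem[Ca]{Ca} L. Cantier, {\em The unitary Cuntz semigroup on the classification of non-simple $C^*$-algebras}, arXiv:2111.06926.

\bibitem[CS]{CS} A. Connes and G. Skandalis, {\em The longitudinal index theorem for foliations}, Publ. Res. Inst. Math. Sci. 20 (1984).

\bibitem[Da]{Da} M. Dadarlat, {\em On the topology of the Kasparov groups and its applications}, J. Funct. Anal. 228 (2005).

\bibitem[DE]{DE} M. Dadarlat and S. Eilers, {\em The Bockstein map is necessary}, Canad. Math. Bull. 42 (1999).

\bibitem[DL]{DL} M. Dadarlat and T. A. Loring, {\em A universal multicoefficient theorem for the Kasparov groups}, Duke Math. J. 84 (1996).

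\bibitem[DM]{DM} M. Dadarlat and R. Meyer, {\em $E$-theory for $C^*$-algebras over topological spaces}, J. Funct. Anal. 263 (2012); arXiv:0912.0283.

\bibitem[DP]{DP} M. Dadarlat and C. Pasnicu, {\em Continuous fields of Kirchberg $C^*$-algebras}, J. Funct. Anal. 226 (2005); arXiv:math/0409124.

\bibitem[DSS]{DSS} I. Dell'Ambrogio, G. Stevenson and J. \v S\v tov\'\i\v cek, {\em Gorenstein homological algebra and universal coefficient theorems}, arXiv:1510.00426.

\bibitem[Ef]{Ef} A. I. Efimov, {\em $K$-theory and localizing invariants of large categories}, arXiv:2405.12169.

\bibitem[G1]{G1} J. Gabe, {\em Lifting theorems for completely positive maps}, J. Noncommut. Geom. 16 (2022); arXiv:1508.00389.

\bibitem[G2]{G2} J. Gabe, {\em Classification of $\OO_\infty$-stable $C^*$-algebras}, Mem. Amer. Math. Soc. 293 (2024); arXiv:1910.06504.

\bibitem[GJL]{GJL} G. Gong, C. Jiang and L. Li, {\em Hausdorffified algebraic $K_1$ group and invariants for $C^*$-algebras with the ideal property}, arXiv:1905.12453.

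\bibitem[KP]{KP} J. Kaminker and I. Putnam, {\em $K$-theoretic duality for shifts of finite type}, Comm. Math. Phys. 187 (1997).

\bibitem[Ki]{Ki} E. Kirchberg, {\em Das nicht-kommutative Michael-Auswahlprinzip und die Klassifikation nicht-einfacher Algebren}, in: $C^*$-Algebras (M\"unster, 1999), Springer, 2000.

\bibitem[LP]{LP} H. Lin and N. C. Phillips, {\em Classification of direct limits of even Cuntz-circle algebras}, Mem. Amer. Math. Soc. 118 (1995); arXiv:funct-an/9404001.

\bibitem[MN1]{MN1} R. Meyer and R. Nest, {\em $C^*$-algebras over topological spaces: the bootstrap class}, M\"unster J. Math. 2 (2009); arXiv:0712.1426.

\bibitem[MN2]{MN2} R. Meyer and R. Nest, {\em $C^*$-algebras over topological spaces: filtrated $K$-theory}, Canad. J. Math. 64 (2012); arXiv:0810.0096.

\bibitem[Ne]{Ne} A. Neeman, {\em On a theorem of Brown and Adams}, Topology 36 (1997).

\bibitem[NT]{NT} K. E. Nielsen and K. Thomsen, {\em Limits of circle algebras}, Expo. Math. 14 (1996).

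\bibitem[Ph]{Ph} N. C. Phillips, {\em A classification theorem for nuclear purely infinite simple $C^*$-algebras}, Doc. Math. 5 (2000).

\bibitem[R1]{R1} M. R{\o}rdam, {\em Classification of extensions of certain $C^*$-algebras by their six term exact sequences in $K$-theory}, Math. Ann. 308 (1997).

\bibitem[R2]{R2} M. R{\o}rdam, {\em Classification of Nuclear, Simple $C^*$-Algebras}, Encyclopaedia Math. Sci. 126, Springer, 2002.

\bibitem[RS]{RS} J. Rosenberg and C. Schochet, {\em The K\"unneth theorem and the universal coefficient theorem for Kasparov's generalized $K$-functor}, Duke Math. J. 55 (1987).

\bibitem[TW]{TW} A. S. Toms and W. Winter, {\em Strongly self-absorbing $C^*$-algebras}, Trans. Amer. Math. Soc. 359 (2007).

\end{thebibliography}

\end{document}
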